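\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Prop]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\len}{\mathbf l}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Diff}{\operatorname{Diff}^\infty}

\begin{document}

\title[Dependence of equilibrium states on the dynamics]{Equilibrium states for non-uniformly hyperbolic systems: almost Lipschitz response and the optimal H\"older exponent}
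\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the pressure and the equilibrium state depend on the map, for $C^\infty$ surface diffeomorphisms and hyperbolic potentials with a unique equilibrium state. For Lipschitz potentials we prove that, along every smooth one-parameter family, both have finite $p$-variation for all $p>1$. Hence at almost every parameter they are H\"older continuous with every exponent less than one. No genericity or transversality is assumed. We also find the exponent that is valid at all parameters. For the topological entropy it is, up to the endpoint, the entropy divided by the growth rate of the derivative, and examples show that this is optimal. The proofs use a quasi-compact transfer operator acting on functions of unoriented arcs. The theorem on $p$-variation also holds for non-uniformly expanding local diffeomorphisms in any dimension.
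\end{abstract}

\maketitle

\section{Introduction}

A chaotic dynamical system has many invariant measures, and the thermodynamic formalism singles out a few of them by a variational problem. If $f$ is a continuous map of a compact metric space and $\phi$ is a continuous potential, the \emph{pressure} is
\[
P(f,\phi)=\sup_\nu\Big\{h_\nu(f)+\int\phi\,d\nu\Big\},
\]
where $\nu$ runs over the invariant probability measures. The measures attaining the supremum are the \emph{equilibrium states}. For $\phi=0$ one obtains the topological entropy and the measures of maximal entropy.

For uniformly hyperbolic systems and smooth potentials, these objects depend analytically on the potential and smoothly on the map; see \cite{GL}. Beyond uniform hyperbolicity the two variables behave differently. Afonso, Ramos and Siqueira \cite{ARS} proved a spectral gap for a family of non-uniformly expanding local diffeomorphisms with hyperbolic potentials, and deduced analyticity in the potential. They contrast this with the dependence on the map, for which \cite{AlRS} gives continuity. Bomfim, Castro and Varandas \cite{BCV} obtained differentiability in the map when the contraction is weak and the potential is nearly constant. One would like to know how much regularity survives without such restrictions, when the map goes through arbitrary bifurcations.

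The classical test case is that of $C^\infty$ surface diffeomorphisms with positive entropy. A single such map is now well understood. Buzzi, Crovisier and Sarig proved that there are finitely many ergodic measures of maximal entropy, and that they mix exponentially up to a period \cite{BCS1,BCS2,BCS3}. Luo and Yang \cite{LuY} obtained exponential mixing and analyticity in the potential when the oscillation of the potential is smaller than the entropy. Liao and Tong \cite{LT} counted periodic orbits with an exponential error term. On the dependence on the map, the literature known to us says much less. The entropy is continuous, by theorems of Katok, Yomdin and Newhouse \cite{Ka,Yo1,Ne}, and Yomdin \cite{Yo2} gave a logarithmic modulus of semicontinuity for analytic maps. Continuity results for the entropy and the maximal measures have been extended to finite smoothness \cite{Bur,BLY} and, under an entropy gap, to higher dimensions \cite{BLT}.

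The quadratic family suggests what to expect. Its entropy is monotone \cite{MT}, hence of bounded variation. Dobbs and Mihalache \cite{DM} showed that its local H\"older exponent is governed by the ratio of the entropy to the Lyapunov exponent of the critical value. On surfaces one cannot count on monotonicity, since periodic orbits are both created and destroyed near a generic homoclinic tangency \cite{KKY}.

We prove counterparts of both facts for surface diffeomorphisms. Along \emph{every} smooth family with a unique equilibrium state, the pressure and the equilibrium state have finite $p$-variation for every $p>1$. So the response to a change of parameter is almost Lipschitz at almost every parameter. At the remaining parameters the response is H\"older with an explicit exponent, which is optimal for the entropy. The first result also holds in the setting of \cite{ARS}, for smooth maps, without the domination and small variation hypotheses made there.

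The main idea is to let the map act on additive functions of unoriented arcs, the basic example being length. Additivity prevents overcounting, and the absence of orientation prevents cancellation, so the leading eigenvalue is exactly $e^{P(f,\phi)}$. We show that the images of two nearby arcs approach each other on average, and this gives quasi-compactness. The pressure is then approximated exponentially well by ratios of lengths of iterated arcs. By Stokes' theorem, the variation of such a length in the parameter is bounded by an area in the unit tangent bundle, and Yomdin's theory controls this area.

Several ingredients are borrowed. Our norms are modelled on those of Demers and Liverani \cite{DL} and Gou\"ezel and Liverani \cite{GL}, although here there are no invariant cones. That a curve creates no entropy while its tangent direction is not expanded is a central idea of \cite{BCS2,Bur}. The perturbation theory is that of Keller and Liverani \cite{KL}.

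Section~\ref{s.results} contains the statements and Section~\ref{s.prelim} the tools. Quasi-compactness is proved in Section~\ref{s.gap}, and simplicity of the leading eigenvalue in Section~\ref{s.simple}. Section~\ref{s.reg} treats the dependence on the map, Section~\ref{s.appl} the non-uniformly expanding maps, and Section~\ref{s.ex} the examples.

\section{Definitions and main results}\label{s.results}

Except in Section~\ref{s.appl}, $M$ is a closed Riemannian surface. We embed it isometrically in a Euclidean space and measure distances there. For $0<\alpha\le1$, the space $C^\alpha$ has the norm $\|\psi\|_\alpha=\|\psi\|_0+|\psi|_\alpha$, the sum of the supremum norm and the H\"older constant. For $\alpha=1$ this is the space of Lipschitz functions. The dual norm on measures is $\|\cdot\|_\alpha^*$. On probability measures, $\|\cdot\|_1^*$ is equivalent to the Wasserstein distance.

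For $f\in\Diff(M)$ and a real potential $\phi\in C^\alpha(M)$, put
\[
\Delta(f,\phi)=P(f,\phi)-\max_\nu\int\phi\,d\nu,\qquad
\lambda^+(f)=\lim_{n\to\infty}\frac1n\log\|Df^n\|_0,
\]
and $\lambda(f)=\min\{\lambda^+(f),\lambda^+(f^{-1})\}$. Equilibrium states exist by \cite{Ne}. As in \cite{IR}, we call $\phi$ \emph{hyperbolic} if $\Delta(f,\phi)>0$. This means that all its equilibrium states have positive entropy. By Ruelle's inequality $\Delta(f,\phi)\le\lambda(f)$. Note that $\Delta(f,0)=\htop(f)$.

Let $\cH^\alpha\subset\Diff(M)\times C^\alpha(M)$ be the set of pairs $(f,\phi)$ such that $\phi$ is hyperbolic and has a unique equilibrium state $\mu_{f,\phi}$. By \cite{BCS1}, it contains every pair with $f$ transitive and $\sup\phi-\inf\phi<\htop(f)$. It is open, by Theorem~\ref{t.holder} below.

A \emph{smooth family} $(f_t)_{t\in[0,1]}$ is one for which $(t,x)\mapsto f_t(x)$ is $C^\infty$. Given $\phi$, we write
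\[
D(t,t')=|P(f_t,\phi)-P(f_{t'},\phi)|+\|\mu_{f_t,\phi}-\mu_{f_{t'},\phi}\|_1^*.
\]

\begin{maintheorem}\label{t.var}
Let $(f_t)$ be a smooth family and $\phi$ a Lipschitz potential, with $(f_t,\phi)\in\cH^1$ for all $t$. Then, for every $p>1$,
\[
\sup_{t_0<t_1<\dots<t_m}\ \sum_{i=1}^{m}D(t_{i-1},t_i)^p<\infty .
\]
For $0<\kappa<1$, the estimate $D(t,t+s)=O(|s|^\kappa)$ as $s\to0$ holds for all $t$ outside a set of Hausdorff dimension at most $\kappa$. In particular, at Lebesgue almost every $t$ it holds for all $\kappa<1$.
\end{maintheorem}

A non-constant continuous function has infinite $p$-variation for $p<1$, so only the endpoint $p=1$ is left undecided. We do not prove differentiability almost everywhere. The next two theorems describe the worst parameters.

\begin{maintheorem}\label{t.holder}
The set $\cH^\alpha$ is open. Let $(f,\phi)\in\cH^\alpha$ and
\[
0<\gamma<\min\{\alpha,\ \Delta(f,\phi)/\lambda(f)\}.
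\]
There is $C>0$ such that, for all $(g,\psi)$ and $(\tilde g,\psi)$ in a neighbourhood of $(f,\phi)$,
\[
|P(g,\psi)-P(\tilde g,\psi)|+\|\mu_{g,\psi}-\mu_{\tilde g,\psi}\|_\alpha^*\le C\|g-\tilde g\|_0^\gamma .
\]
Moreover $P(g,\psi)$ and $\mu_{g,\psi}$ are analytic in $\psi$.
\end{maintheorem}

For the topological entropy and the measure of maximal entropy, every exponent below $\htop(f)/\lambda(f)$ is therefore allowed. This threshold cannot be raised.

\begin{maintheorem}\label{t.sharp}
Given $0<\kappa<\kappa'<1$, there is a smooth family of diffeomorphisms of the sphere such that $(f_0,0)\in\cH^1$, $\htop(f_0)/\lambda(f_0)=\kappa$, and
\[
\htop(f_t)-\htop(f_0)\ge t^{\kappa'}\quad\text{for all small }t>0 .
\]
\end{maintheorem}

\subsection*{The transfer operator and its spectrum}
An \emph{arc} is a $C^\infty$ immersion $\sigma:[0,1]\to M$. A \emph{functional} $\Phi$ assigns a complex number $\Phi(\sigma,\omega)$ to each arc $\sigma$ and each $\omega\in C^\alpha[0,1]$. It must be linear in $\omega$, additive when the arc is cut into finitely many subarcs, and invariant under smooth reparametrizations of the pair $(\sigma,\omega)$, including those that reverse orientation. We write $\Phi(\sigma)=\Phi(\sigma,1)$. We write $\Phi\ge0$ if $\Phi(\sigma,\omega)\ge0$ whenever $\omega\ge0$. The basic example is the length $\len(\sigma,\omega)=\int_0^1\omega\,|\sigma'|\,dt$. The \emph{transfer operator} is
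\[
(\cL_{f,\phi}\Phi)(\sigma,\omega)=\Phi\big(f\circ\sigma,\ \omega\,e^{\phi\circ\sigma}\big).
\]

\begin{maintheorem}\label{t.gap}
Let $(f,\phi)\in\cH^\alpha$. There is a Banach space $\cB$ of functionals, containing $\len$, with the following property for all $(g,\psi)$ near $(f,\phi)$. The spectral radius of $\cL_{g,\psi}$ on $\cB$ is $e^{P(g,\psi)}$, this number is an algebraically simple eigenvalue, and the essential spectral radius is strictly smaller.
\end{maintheorem}

There may be other eigenvalues of maximal modulus, since we do not assume that $\mu_{f,\phi}$ is mixing.

\section{Preliminaries}\label{s.prelim}

In this section $f\in\Diff(M)$ and the real potential $\phi\in C^\alpha(M)$ are arbitrary, and $P=P(f,\phi)$. Constants $C$ do not depend on $n$ or on the curves considered. We often omit the composition sign.

\subsection{Pressure and unstable manifolds}
Let $S_n\phi$ be the Birkhoff sum, $\mathbf e_n(x)=\frac1n\sum_{j<n}\delta_{f^jx}$ the empirical measure, and
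\[
B_n(x,\rho)=\{y:|f^jx-f^jy|\le\rho\text{ for }0\le j\le n\}
\]
the dynamical ball. We use four known facts.

\smallskip
\noindent(P1) For $\rho,\eps>0$, every $(n,\rho)$-separated set $E$ satisfies $\sum_{x\in E}e^{S_n\phi(x)}\le Ce^{(P+\eps)n}$. This holds for any continuous map of a compact metric space \cite{Wa}.

\smallskip
\noindent(P2) Suppose that $\mu$ is the only equilibrium state, and let $U$ be a weak$^*$ neighbourhood of $\mu$. There is $c_U>0$, independent of $\rho$, such that the part of this sum with $\mathbf e_n(x)\notin U$ is at most $Ce^{(P-c_U)n}$.

Indeed, cover the complement of $U$ by finitely many closed convex sets not containing $\mu$. For each of them, Misiurewicz's proof of the variational principle \cite[Theorem 9.10]{Wa} bounds the growth rate by $h_\nu(f)+\int\phi\,d\nu$, for some invariant $\nu$ in that set. The entropy is upper semicontinuous \cite{Ne}, so this quantity stays away from $P$.

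\smallskip
\noindent(P3) If $\Delta(f,\phi)>0$, then for every $\eps>0$ there is an arc $\sigma$ with
\[
\limsup_{n\to\infty}\frac1n\log\int_0^1e^{S_n\phi\circ\sigma}|(f^n\sigma)'|\,dt\ge P-\eps .
\]
One takes a local unstable manifold of a horseshoe of pressure at least $P-\eps$. Such horseshoes exist \cite{Ka,Ge}, because ergodic equilibrium states have positive entropy.

\smallskip
\noindent(P4) Let $\mu$ be ergodic with positive entropy. For almost every $x$, the unstable manifold $W^u(x)$ is an injectively immersed $C^\infty$ line. A compact $C^1$ curve through $x$ is a piece of this line if and only if the lengths of its backward iterates decrease exponentially \cite{BP}. The conditional measures of $\mu$ on unstable manifolds have no atoms \cite{LY}. Hence a measurable set that meets each unstable manifold in a countable set is null.

\subsection{Yomdin charts}
Extend $f$ and $f^{-1}$ to compactly supported smooth maps of the Euclidean space, and fix $\Lambda>0$ such that $e^\Lambda$ exceeds their Lipschitz constants. Then $\|D^kf^n\|_0\le C_ke^{k\Lambda n}$.

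Let $X$ be the unit tangent bundle of $M$ and $\hat f$ the induced map of $X$. An arc $\sigma$ lifts to $\hat\sigma=(\sigma,\sigma'/|\sigma'|)$. Functions on $M$ are also regarded as functions on $X$. Define
\[
a(x,v)=\log|Df(x)v|,\qquad b(x,v)=\log|\det Df(x)|-a(x,v).
\]
Thus $e^{S_nb(x,v)}$ is the factor by which $Df^n(x)$ multiplies distances to the line $\mathbb Rv$. It is at most $\|Df^n(x)\|$.

Given $r\ge3$, let $\cY$ be the set of arcs whose derivatives of orders $1,\dots,r$ are bounded by $1$. For an interval $J\subset[0,1]$, let $\theta_J:[0,1]\to J$ be the increasing affine bijection. We call $J$ an \emph{$n$-chart} for $\sigma$ if $f^j\sigma\theta_J\in\cY$ for $0\le j\le n$.

Let $w\ge0$ be a function on $X$ and $\sigma\in\cY$. Consider finite families of $n$-charts $J$ with numbers $w_J\ge0$, such that each $t$ with $w(\hat\sigma(t))>0$ lies in some $J$ with $w(\hat\sigma(t))\le w_J$. We define $[w]_n$ as the supremum over $\sigma\in\cY$ of the infimum of $\sum_Jw_J$. For an indicator function, this counts the charts needed to cover a set. Taking unions of families, and charts of charts, we get
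\begin{equation}\label{e.submult}
[\max(w,w')]_n\le[w]_n+[w']_n,\qquad [w\cdot(w'\circ\hat f^n)]_{n+m}\le[w]_n[w']_m .
\end{equation}

The next lemma is Yomdin's estimate for curves. Item (ii) is a simple form of the idea from \cite{BCS2,Bur} mentioned in the introduction.

\begin{Lemma}\label{l.yomdin}
Given $\eps>0$, for every large $r$ there are $\rho\in(0,1)$ and $C$ such that:
\begin{enumerate}
\item[(i)] $[1_{B_n(x,\rho)}]_n\le Ce^{\eps n}$ for all $x$;
\item[(ii)] $[1_E]_n\le CRe^{\eps n}$ if $R\ge1$ and $E=\{e^{S_ja}\le R\text{ for }0\le j\le n\}$;
\item[(iii)] $[e^{S_n\phi}]_n\le Ce^{(P+\eps)n}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose $\Lambda/r<\eps/2$. Take a large integer $L$, and then $\rho$ small. Call a curve \emph{small} if its derivatives of orders $1,\dots,r$ are bounded by $\rho$. If $\tau$ is small, then $f^i\tau\in\cY$ for $0\le i\le L$. Also $\|(f^L\tau)^{(r)}\|_0\le2e^{\Lambda L}\rho$, since the nonlinear terms in the chain rule are $O(\rho^2)$.

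Cut $[0,1]$ into $\lceil(2e^{\Lambda L})^{1/r}\rceil$ equal intervals $J$. Each curve $u=f^L\tau\theta_J$ is within $\rho$ of a polynomial $Q$ of degree less than $r$, together with its first $r$ derivatives. For any point $z$,
\[
\{|u-z|\le\rho\}\subset\{|Q-z|\le2\rho\},\qquad\{|u'|\le\rho\}\subset\{|Q'|\le2\rho\}.
\]
Each set on the right is a union of at most $r$ intervals, on which $Q$ oscillates by at most $4\rho$. By Markov's inequality for polynomials, each such interval splits into a number of pieces depending only on $r$, on which the rescaled curve $u$ is small. Altogether this step produces at most $C_re^{\Lambda L/r}\le e^{\eps L}$ small curves.

For (i), cut $\sigma$ into $\lceil1/\rho\rceil$ small curves, and repeat the step $\lfloor n/L\rfloor$ times with $z=f^Lx,f^{2L}x,\dots$. For (ii), start with $\lceil R/\rho\rceil$ pieces. At the points to be covered, all rescaled iterates then have speed at most $\rho$, and we use the second inclusion. For (iii), apply (i) with $\eps/3$ and decrease $\rho$ so that $\phi$ varies by at most $\eps/3$ on $\rho$-balls. Then sum over a maximal separated set, using (P1).
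\end{proof}

\begin{Cor}\label{c.ld}
Suppose that $\mu$ is the only equilibrium state, and let $U$ be a neighbourhood of $\mu$. For every arc $\sigma$,
\[
e^{-nP}\int_{\{t:\ \mathbf e_n(\sigma(t))\notin U\}}e^{S_n\phi\circ\sigma}|(f^n\sigma)'|\,dt\longrightarrow0 .
\]
\end{Cor}

\begin{proof}
Take $\eps<c_U$ and $r$ large, and cut $\sigma$ into elements of $\cY$. The image of an $n$-chart under $f^n\sigma$ has length at most $1$. Now argue as for (iii), with a maximal separated subset of $\{\mathbf e_n\notin U\}$ and with (P2) in place of (P1).
\end{proof}

\subsection{Tiles}
Let $\cK=\cK_r\subset\cY$ be the set of arcs with constant speed $\ell=\ell(\sigma)\le1$ and $\|\sigma^{(k)}\|_0\le\ell$ for $2\le k\le r$. These arcs may be arbitrarily short.

\begin{Lemma}\label{l.arclength}
Let $\sigma,\tilde\sigma\in\cK$ have lengths $\ell,\tilde\ell$. Let $h$ be an increasing homeomorphism of $[0,1]$ with $\|\sigma-\tilde\sigma h\|_0\le d$. Then
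\[
|\ell-\tilde\ell|\le3d,\qquad\tilde\ell\,\|h-\mathrm{id}\|_0\le6d,\qquad\|\sigma-\tilde\sigma\|_0\le7d .
\]
\end{Lemma}

\begin{proof}
The unit vector $v=\sigma'/\ell$ satisfies $|v'|\le1$. Integration by parts gives
\[
\ell t-\tilde\ell h(t)\le\int_0^t\langle v,d(\sigma-\tilde\sigma h)\rangle\le3d .
\]
By symmetry $|\ell t-\tilde\ell h(t)|\le3d$ for all $t$. The three estimates follow in turn.
\end{proof}

There is $\eta_r>0$ with the following property. If an arc $\tau$ of length at most $1$ satisfies
\begin{equation}\label{e.flat}
\|\tau^{(k)}\|_0\le\eta_r\min|\tau'|\qquad(2\le k\le r),
\end{equation}
then its speed varies by a factor at most $2$, and its reparametrization with constant speed belongs to $\cK$. This is because $\tau$, dilated to unit length, is $C^r$ close to a straight segment.

Let $g\in\Diff(M)$ and $\sigma\in\cK$. An interval $J$ is an \emph{$n$-tile} if $|J|\le1/4$, the arc $g^n\sigma\theta_J$ satisfies \eqref{e.flat}, and
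\begin{equation}\label{e.tile}
\sum_{j=0}^n\|(g^j\sigma\theta_J)'\|_0^\alpha\le1 .
\end{equation}
An \emph{$n$-tiling} is a finite partition of $[0,1]$ into $n$-tiles, up to endpoints. Subintervals of tiles are tiles. For fixed $n$, every sufficiently short interval is a tile, uniformly in $\sigma\in\cK$ and in $g$ near $f$.

For a tile $J$, let $\tau_J=g^n\sigma\pi_J\in\cK$ be the reparametrization with constant speed. Here $\pi_J:[0,1]\to J$ satisfies $0<\pi_J'\le2|J|\le1/2$. For a potential $\psi$, possibly complex, put
\[
W(J)=\sup_J|e^{S_n\psi\circ\sigma}|,\qquad N(t)=\frac{\ell(\sigma)\,|\det Dg^n(\sigma(t))|}{|(g^n\sigma)'(t)|},\qquad N(J)=\sup_JN,
\]
where Birkhoff sums refer to $g$. For $g=f$ we have $N=e^{S_nb\circ\hat\sigma}$. By \eqref{e.flat} and \eqref{e.tile}, both $|e^{S_n\psi\circ\sigma}|$ and $N$ vary on a tile by a factor bounded independently of $n$.

\begin{Lemma}\label{l.tiles}
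Let $g=f$ and $\eps>0$, and let $r$ be large. Every $n$-chart for $\sigma\in\cK$ is a union of at most $Ce^{\eps n}$ $n$-tiles. Consequently, if $w>0$ and $w\circ\hat\sigma$ varies by a bounded factor on $n$-tiles, there is an $n$-tiling with
\[
\sum_J\sup_Jw\circ\hat\sigma\le Ce^{\eps n}[w]_n .
\]
\end{Lemma}

\begin{proof}
Let $J$ be a chart, $\tau=f^n\sigma\theta_J$, $s=\ell(\sigma)|J|$ and $m=se^{-\Lambda n}$. Then $m\le|\tau'|\le me^{2\Lambda n}$. Also $\|\tau^{(r)}\|_0\le Cse^{\Lambda n}$. If $se^{\Lambda n}\ge1$, this holds because $J$ is a chart. Otherwise the chain rule bounds $\tau^{(r)}$ by $C\sum_{k=1}^r(se^{\Lambda n})^k$.

Cut $[0,1]$ into at most $Ce^{2\Lambda n/(r-1)}$ intervals $I$ with $\|\tau^{(r)}\|_0|I|^{r-1}\le m/2$. On each of them, $\tau'$ is within $m/2$ of its Taylor polynomial $Q$ of degree $r-2$. Cut again where $|Q|$ crosses a power of $2$. This gives at most $Cn$ intervals $I'$ on which $|Q|$ varies by a factor at most $2$. Markov's inequality and Taylor's formula give
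\[
|I'|^{k-1}\sup_{I'}|\tau^{(k)}|\le C\min_{I'}|\tau'|\qquad(2\le k\le r).
\]
Cutting each $I'$ into $Cn^{1/\alpha}$ equal parts yields tiles. Their number is at most $Cn^{1+1/\alpha}e^{2\Lambda n/(r-1)}$, which proves the first assertion.

For the second, take a family $(J,w_J)$ as in the definition of $[w]_n$, and split each chart into tiles. Keep the tiles that contain a point $t$ with $w(\hat\sigma(t))\le w_J$. They cover $[0,1]$, and we shrink them to a partition.
\end{proof}

\section{Quasi-compactness of the transfer operator}\label{s.gap}

Fix $(f,\phi)\in\cH^\alpha$. Subtracting a constant from $\phi$, we assume $P(f,\phi)=0$. Write $\Delta=\Delta(f,\phi)$, fix $0<\gamma<\min\{\alpha,\Delta/\lambda^+(f)\}$, and put
\[
\beta=\alpha-\gamma,\qquad\delta=\frac{\Delta-\gamma\lambda^+(f)}{20},\qquad c=\frac{\delta\min\{\beta,\gamma\}}{10}.
\]
Let $0<\eps<c/10$, and take $r$ so large that Lemmas~\ref{l.yomdin} and~\ref{l.tiles} apply. It will matter that $c$ does not depend on $\eps$. Since $\frac1n\max S_n\phi\to-\Delta$,
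\begin{equation}\label{e.sup}
\max e^{S_n\phi}\cdot\|Df^n\|_0^\gamma\le Ce^{(\eps-20\delta)n}.
\end{equation}

\subsection{Contraction on average}

\begin{Prop}\label{p.key}
$[e^{S_n(\phi+\gamma b)}]_n\le Ce^{-4cn}$ for all $n$.
\end{Prop}

\begin{proof}
Write $w_k=e^{S_k(\phi+\gamma b)}$ and consider the open subsets of $X$
\begin{align*}
E_k^1&=\{S_kb<-\delta k\},\\
E_k^2&=\{S_ja<\delta k\text{ for }0\le j\le k\},\\
E_k^3&=\{S_ja-S_ia>-\delta k\text{ and }S_jb-S_ib>-2\delta k\text{ for }0\le i\le j\le k\}.
\end{align*}
We claim that for all large $k$
\begin{equation}\label{e.block}
[1_{E_k^\iota}w_k]_k\le e^{-\gamma\delta k/2}\qquad(\iota=1,2,3).
\end{equation}
For $\iota=1$, Lemma~\ref{l.yomdin}(iii) gives the bound $Ce^{(\eps-\gamma\delta)k}$. For $\iota=2$, Lemma~\ref{l.yomdin}(ii) and \eqref{e.sup} give $Ce^{(2\eps-19\delta)k}$.

Now let $(x,v)\in E_k^3$. In orthonormal frames whose first vectors follow the orbit of $v$, the matrices of $Df^{-1}$ are triangular and bounded, with diagonal entries $e^{-a}$ and $\pm e^{-b}$. Multiplying them gives
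\[
\|Df^{-(j-i)}(f^jx)\|\le Cke^{3\delta k}\le e^{4\delta k}\qquad(0\le i\le j\le k).
\]
Let $y$ be at Riemannian distance at most $e^{-9\delta k}$ from $f^kx$, and write $f^{-i}y=\exp_{f^{k-i}x}(z_i)$. Then $z_{i+1}=Df^{-1}z_i+O(|z_i|^2)$. By induction on $i\le k$,
\[
|z_i|\le e^{4\delta k}\big(e^{-9\delta k}+Cke^{-10\delta k}\big)\le2e^{-5\delta k}.
\]
Hence $x\in B_k(f^{-k}y,\rho)$. Letting $y$ run over an $e^{-9\delta k}$-net, we cover the projection of $E_k^3$ by $Ce^{18\delta k}$ dynamical balls. Lemma~\ref{l.yomdin}(i) and \eqref{e.sup} give the bound $Ce^{(2\eps-2\delta)k}$. This proves \eqref{e.block}.

Suppose that the Birkhoff averages of $a$ and $b$ converge at a point of $X$, to $\bar a$ and $\bar b$. For all large $k$, the point lies in $E_k^1$ if $\bar b<-\delta$, in $E_k^2$ if $\bar a\le0$, and in $E_k^3$ otherwise. Take $k_0$ large and $\eta>0$ small. The set of $\hat f$-invariant probabilities is compact, so there is $k_1$ such that the open set
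\[
O=\bigcup_{k_0\le k\le k_1}\big(E_k^1\cup E_k^2\cup E_k^3\big)
\]
has measure greater than $1-\eta$ for all of them. Therefore, for large $n$, every orbit segment of length $n$ has at most $\eta n$ points outside $O$.

Cut such a segment from left to right. If the current point lies in $O$ and at least $k_1$ steps remain, cut off a block of length $k\in[k_0,k_1]$ and type $\iota$, where the point lies in $E_k^\iota$. Otherwise cut off a single step. There are at most $n/k_0$ blocks and at most $\eta n+k_1$ single steps. So there are at most $Ce^{\eps n}$ patterns of lengths and types, if $k_0$ is large and $\eta$ is small. Put $C_0=\max\{1,[w_1]_1\}$. By \eqref{e.submult} and \eqref{e.block},
\[
[w_n]_n\le Ce^{\eps n}\,C_0^{\eta n+k_1}\,e^{-\gamma\delta(n-\eta n-k_1)/2}.
\]
Since $\gamma\delta/2\ge5c$, this is at most $Ce^{-4cn}$ when $\eta$ is small.
\end{proof}

\begin{Prop}\label{p.tiling}
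For every large $n$ there are $\ell_0\in(0,1)$ and a neighbourhood $\cN$ of $(f,\phi)$ in $\Diff(M)\times C^\alpha(M,\mathbb C)$ with the following properties, for all $(g,\psi)\in\cN$. Every $\sigma\in\cK$ has an $n$-tiling such that
\begin{equation}\label{e.T}
\sum_JW(J)\le e^{3\eps n},\quad\sum_JW(J)N(J)^\gamma\le e^{-2cn},\quad\sum_JW(J)|J|^\beta\le e^{-2cn}.
\end{equation}
If $\ell(\sigma)\le\ell_0$, it also has an $n$-tiling such that
\begin{equation}\label{e.short}
\sum_JW(J)\ell(\tau_J)^\gamma\le e^{-2cn}\ell(\sigma)^\gamma .
\end{equation}
\end{Prop}

\begin{proof}
First let $(g,\psi)=(f,\phi)$. Apply Lemma~\ref{l.tiles} to
\[
w=\max\{e^{S_n\phi-\eps n},\ e^{S_n(\phi+\gamma b)+4cn}\},
\]
which satisfies $[w]_n\le C$. The first two sums in \eqref{e.T} are then at most $Ce^{2\eps n}$ and $Ce^{-3cn}$. In the third sum, at most $e^{\delta n}$ tiles have $|J|\ge e^{-\delta n}$, and each has $W(J)\le Ce^{-19\delta n}$. The other tiles contribute at most $Ce^{(2\eps-\beta\delta)n}$. So this sum is also at most $Ce^{-3cn}$.

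An arc of length at most $\ell_0=\rho e^{-\Lambda n}$ lies in one dynamical ball, so it has a tiling with at most $Ce^{2\eps n}$ tiles. By \eqref{e.sup}, the sum in \eqref{e.short} is at most $Ce^{-3cn}\ell(\sigma)^\gamma$.

Finally, cut every tile into $\lceil4^{1/\alpha}\rceil$ equal parts, so that \eqref{e.flat} and \eqref{e.tile} hold with a factor $4$ to spare. Fix $n$. As $g\to f$, the derivatives of orders $1,\dots,r$ of $g^j\sigma-f^j\sigma$, for $j\le n$, are $o(1)\ell(\sigma)$ uniformly on $\cK$. On the other hand $|(f^j\sigma)'|\ge e^{-\Lambda n}\ell(\sigma)$. So on a small neighbourhood $\cN$ the intervals remain tiles, and $W$, $N$ and $\ell(\tau_J)$ change by factors at most $2$. All constant factors are absorbed when $n$ is large.
\end{proof}

For a tile $J$ and $\omega\in C^\alpha[0,1]$, put $\omega_J=(\omega e^{S_n\psi\circ\sigma})\circ\pi_J$. By \eqref{e.tile} there is $K\ge1$, independent of $n$, such that
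\begin{equation}\label{e.test}
\|\omega_J\|_\xi\le KW(J)\big(\|\omega\|_0+|J|^\xi|\omega|_\xi\big)\qquad(\xi=\alpha,\beta)
\end{equation}
whenever $\|\psi-\phi\|_\alpha\le1$. We now fix $n$, $\ell_0$ and $\cN$ as in Proposition~\ref{p.tiling}, with
\[
K\le e^{\eps n},\qquad 140Ke^{-2cn}\le e^{-cn}\le1/4 .
\]
From here on constants may depend on $n$, but they are uniform on $\cN$.

\begin{Lemma}\label{l.pair}
There is $s_0>0$ with the following property. Let $\sigma,\tilde\sigma\in\cK$, $\ell=\ell(\sigma)$ and $0<d=\|\sigma-\tilde\sigma\|_0\le s_0\ell$. Then $\sigma$ and $\tilde\sigma$ have $n$-tilings $J_0,\dots,J_{m+1}$ and $\tilde J_0,\dots,\tilde J_{m+1}$, with $m\le C$, such that:
\begin{enumerate}
\item[(i)] the arcs $\tau_{J_i}$ and $\tau_{\tilde J_i}$ have length at most $Cd$ for $i=0$ and $i=m+1$;
\item[(ii)] $\|\pi_{J_i}-\pi_{\tilde J_i}\|_0\le Cd/\ell$ for $1\le i\le m$;
\item[(iii)] $\sum_{i=1}^mW(J_i)\|\tau_{J_i}-\tau_{\tilde J_i}\|_0^\gamma\le70e^{-2cn}d^\gamma$.
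\end{enumerate}
\end{Lemma}

\begin{proof}
Put $s=d/\ell$, $u=g^n\sigma$ and $\tilde u=g^n\tilde\sigma$. The symbol $o(\cdot)$ refers to $s\to0$ and is uniform. By interpolation $\|\sigma'-\tilde\sigma'\|_0\le C\sqrt{d\ell}=o(\ell)$. Thus
\[
|u-\tilde u|\le Cd,\qquad|u'-\tilde u'|=o(\ell),\qquad|u'|\ge\ell/C,\qquad|u''|+|\tilde u''|\le C\ell .
\]
We match $u$ and $\tilde u$ by orthogonal projection. Let $H(t,t')=\langle\tilde u(t')-u(t),u'(t)\rangle$. Then $H(t,t)=O(s\ell^2)$. For $|t'-t|=O(s)$, both $\partial_{t'}H$ and $-\partial_tH$ equal $(1+o(1))|u'(t)|^2$. Hence, for a suitable $C_1$, the equation $H(t,h(t))=0$ has a smooth increasing solution on $I=[2C_1s,1-2C_1s]$ with $|h(t)-t|\le C_1s$.

The vector $\tilde\sigma(h(t))-\sigma(t)$ has size $O(d)$, and its distance to the line $\mathbb R\sigma'(t)$ is at most $d+O(s^2\ell)=(1+o(1))d$. Up to errors $O(d^2)$, it is tangent to $M$ and $Dg^n$ maps it to $\tilde u(h(t))-u(t)$. The latter vector is orthogonal to $u'(t)$. Therefore
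\begin{equation}\label{e.normal}
|\tilde u(h(t))-u(t)|\le2N(t)d .
\end{equation}
Moreover, the values of $N$ and of $|e^{S_n\psi}|$ for $\sigma$ at $t$ and for $\tilde\sigma$ at $h(t)$ agree within a factor $2$.

Take tilings of $\sigma$ and $\tilde\sigma$ satisfying \eqref{e.T}. They have at most $C$ tiles, because $W\ge1/C$. Cut $I$ at the endpoints of the first tiling and at the $h$-preimages of the endpoints of the second. This gives $J_1,\dots,J_m$, and we put $\tilde J_i=h(J_i)$. The four remaining end intervals have length $O(s)$. So they are tiles and satisfy (i).

By \eqref{e.normal} and Lemma~\ref{l.arclength},
\[
\|\tau_{J_i}-\tau_{\tilde J_i}\|_0\le14N(J_i)d,\qquad\ell(\tau_{\tilde J_i})\,\|\pi_{\tilde J_i}^{-1}h\pi_{J_i}-\mathrm{id}\|_0\le Cd .
\]
Since $\pi_{\tilde J_i}'\le C\ell(\tau_{\tilde J_i})/\ell$, the second estimate gives (ii). For (iii), assign to $J_1$ the original tile of $\sigma$ containing it. For $i>1$, assign to $J_i$ an original tile, of $\sigma$ or of $\tilde\sigma$, that begins where $J_i$ or $\tilde J_i$ begins. No tile is used twice. Hence $\sum_iW(J_i)N(J_i)^\gamma\le(1+4)e^{-2cn}$, and (iii) follows.
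\end{proof}

\subsection{The Banach space}
With $\sigma\ne\tilde\sigma$ ranging over $\cK$ and $\omega\ne0$ over $C^\alpha[0,1]$, define
\begin{align*}
|\Phi|_{(0)}&=\sup\frac{|\Phi(\sigma,\omega)|}{\|\omega\|_\alpha},&
|\Phi|_{(1)}&=\sup\frac{|\Phi(\sigma,\omega)|}{\|\omega\|_\beta},\\
|\Phi|_{(2)}&=\sup\frac{|\Phi(\sigma,\omega)|}{\ell(\sigma)^\gamma\|\omega\|_\beta},&
|\Phi|_{(3)}&=\sup\frac{|\Phi(\sigma,\omega)-\Phi(\tilde\sigma,\omega)|}{\|\sigma-\tilde\sigma\|_0^\gamma\|\omega\|_\alpha}.
\end{align*}
Then $|\Phi|_{(0)}\le|\Phi|_{(1)}\le|\Phi|_{(2)}$. Let $\cB$ be the space of functionals with $\|\Phi\|=|\Phi|_{(2)}+|\Phi|_{(3)}<\infty$. Every arc can be cut into reparametrized elements of $\cK$, so $\cB$ is a Banach space. It contains $\len$, by Lemma~\ref{l.arclength}.

The set $\cK$ is totally bounded in the uniform norm, and the unit ball of $C^\alpha$ is totally bounded in $C^\beta$. So the unit ball of $\cB$ is totally bounded for the weak norm $|\cdot|_{(0)}$. We shall also use the interpolation inequality
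\begin{equation}\label{e.interp}
\|\omega\|_\alpha\le1\ \text{ and }\ \|\omega\|_0\le s^\alpha\quad\Longrightarrow\quad\|\omega\|_\beta\le Cs^\gamma .
\end{equation}

\begin{Prop}\label{p.LY}
For $(g,\psi)\in\cN$, the operator $\cL=\cL_{g,\psi}$ satisfies, for all $j\ge0$,
\begin{equation}\label{e.LY}
|\cL^j\Phi|_{(0)}\le Ce^{4\eps j}|\Phi|_{(0)},\qquad\|\cL^j\Phi\|\le Ce^{-cj}\|\Phi\|+Ce^{4\eps j}|\Phi|_{(0)} .
\end{equation}
Its essential spectral radius on $\cB$ is at most $e^{-c}$.
\end{Prop}

\begin{proof}
For any $n$-tiling, $\cL^n\Phi(\sigma,\omega)=\sum_J\Phi(\tau_J,\omega_J)$. By \eqref{e.T} and \eqref{e.test}, $|\cL^n\Phi|_{(i)}\le e^{4\eps n}|\Phi|_{(i)}$ for $i=0,1$. We claim that
\begin{equation}\label{e.triang}
|\cL^n\Phi|_{(i)}\le70Ke^{-2cn}|\Phi|_{(i)}+C|\Phi|_{(i-1)}\qquad(i=1,2,3).
\end{equation}

\emph{Case $i=1$.} Let $\|\omega\|_\beta\le1$. By mollification, write $\omega=\omega^1+\omega^2$ with $\|\omega^1\|_\alpha\le C$, $|\omega^2|_\beta\le2$ and $\|\omega^2\|_0\le e^{-(2c+3\eps)n}$. The first part contributes at most $C|\Phi|_{(0)}$. By \eqref{e.T} and \eqref{e.test}, the second contributes at most $3Ke^{-2cn}|\Phi|_{(1)}$.

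\emph{Case $i=2$.} If $\ell(\sigma)\le\ell_0$, use \eqref{e.short} and \eqref{e.test}. Otherwise use $\ell(\sigma)^{-\gamma}\le\ell_0^{-\gamma}$ and the bound on $|\cL^n\Phi|_{(1)}$.

\emph{Case $i=3$.} Let $\|\omega\|_\alpha\le1$, $d=\|\sigma-\tilde\sigma\|_0$ and $\ell=\ell(\sigma)$. If $d>s_0\ell$, both arcs have length at most $Cd$. By the case $i=2$, both values of $\cL^n\Phi$ are then at most $C|\Phi|_{(2)}d^\gamma$. If $d\le s_0\ell$, use the tilings of Lemma~\ref{l.pair}. The four end tiles contribute at most $C|\Phi|_{(2)}d^\gamma$. A matched pair $J,\tilde J$ contributes
\[
\big(\Phi(\tau_J,\omega_J)-\Phi(\tau_{\tilde J},\omega_J)\big)+\Phi(\tau_{\tilde J},\omega_J-\omega_{\tilde J}).
\]
By (iii) and \eqref{e.test}, the first terms add up to at most $70Ke^{-2cn}|\Phi|_{(3)}d^\gamma$. By (ii), $\|\omega_J-\omega_{\tilde J}\|_0\le C(d/\ell)^\alpha$, so \eqref{e.interp} gives $\|\omega_J-\omega_{\tilde J}\|_\beta\le C(d/\ell)^\gamma$. Since $\ell(\tau_{\tilde J})\le C\ell$ and $m\le C$, the second terms add up to at most $C|\Phi|_{(2)}d^\gamma$. This proves \eqref{e.triang}.

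For large $A$, the equivalent norm $\|\Phi\|'=|\Phi|_{(3)}+A|\Phi|_{(2)}+A^2|\Phi|_{(1)}$ therefore satisfies $\|\cL^n\Phi\|'\le e^{-cn}\|\Phi\|'+C|\Phi|_{(0)}$.

For a single iterate, a fixed fine partition is a tiling, and it satisfies \eqref{e.T} and \eqref{e.short} with constants in place of the exponentials. The same arguments then show that $\cL$ is bounded for $\|\cdot\|$ and for $|\cdot|_{(0)}$, uniformly on $\cN$. Iteration gives \eqref{e.LY}. The last assertion follows from Hennion's theorem \cite{He}.
\end{proof}

\begin{Lemma}\label{l.pert}
The operator $\cL_{g,\psi}$ is holomorphic in $\psi$, with derivative bounded on $\cN$. For $(g,\psi),(\tilde g,\psi)\in\cN$,
\begin{equation}\label{e.pert}
|(\cL_{g,\psi}-\cL_{\tilde g,\psi})\Phi|_{(0)}\le C\|g-\tilde g\|_0^\gamma\,\|\Phi\| .
\end{equation}
\end{Lemma}

\begin{proof}
For $v\in C^\alpha(M)$, let $(M_v\Phi)(\sigma,\omega)=\Phi(\sigma,\omega\cdot(v\circ\sigma))$. By \eqref{e.interp}, $\|v\circ\sigma-v\circ\tilde\sigma\|_\beta\le C\|v\|_\alpha\|\sigma-\tilde\sigma\|_0^\gamma$. Hence $\|M_v\|\le C\|v\|_\alpha$. The first assertion follows, since $\cL_{g,\psi}=M_{\exp(\psi-\phi)}\cL_{g,\phi}$.

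Let $d=\|g-\tilde g\|_0$, $\sigma\in\cK$, $\ell=\ell(\sigma)$ and $\|\omega\|_\alpha\le1$. Use a fixed fine partition as a $1$-tiling for both maps, and mark the objects attached to $\tilde g$ by a tilde. Lemma~\ref{l.arclength}, with $h=\tilde\pi_J^{-1}\pi_J$, gives $\|\tau_J-\tilde\tau_J\|_0\le7d$ and $\|\pi_J-\tilde\pi_J\|_0\le Cd/\ell$. We conclude as for the matched pairs in the case $i=3$ above.
\end{proof}

\subsection{The spectral radius}

\begin{Prop}\label{p.radius}
Let $(g,\psi)\in\cN$ with $\psi$ real, and put $P=P(g,\psi)$ and $\cL=\cL_{g,\psi}$. No eigenvalue of $\cL$ has modulus greater than $e^P$. If $\Delta(g,\psi)>0$ and $P>-c$, then $e^P$ is the spectral radius and a pole of $(z-\cL)^{-1}\len$, and there is an eigenvector $\Phi\ge0$ for $e^P$.
\end{Prop}

\begin{proof}
Fix an arc $\sigma$ and $\eps'>0$. For any $r'\ge r$ we can cut $\sigma$ into elements of $\cK_{r'}\subset\cK_r$. Apply Lemmas~\ref{l.yomdin}(iii) and~\ref{l.tiles} to $(g,\psi)$, with $r'$ large. Together with \eqref{e.test}, they give
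\[
|\cL^j\Phi(\sigma,\omega)|\le C_{\sigma,\omega,\eps'}\,e^{(P+\eps')j}|\Phi|_{(0)} .
\]
So an eigenvector whose eigenvalue has modulus greater than $e^P$ vanishes on every arc.

Now assume $\Delta(g,\psi)>0$ and $P>-c$. The resolvent is meromorphic on $|z|>e^{-c}$, and the series $\sum_jz^{-j-1}\cL^j\len(\sigma)$ has nonnegative coefficients. By Pringsheim's theorem, $\limsup_j(\cL^j\len(\sigma))^{1/j}$ is a pole of $(z-\cL)^{-1}\len$ whenever it exceeds $e^{-c}$. By (P3), the supremum of these numbers over $\sigma$ is $e^P$. Poles do not accumulate at $e^P$, so $e^P$ is a pole. If $k$ is its order, take
\[
\Phi=\lim_{z\downarrow e^P}(z-e^P)^k\sum_{j\ge0}z^{-j-1}\cL^j\len .\qedhere
\]
\end{proof}

\section{Simplicity of the leading eigenvalue}\label{s.simple}

So far we have not used the uniqueness of the equilibrium state $\mu=\mu_{f,\phi}$. This measure is ergodic and has positive entropy. Let $\cL=\cL_{f,\phi}$, and let $\Phi\in\cB$ be any nonzero functional with $\cL\Phi=\Phi\ge0$. The property $\Phi(\sigma)=0$ passes to subarcs and to images under $f^{\pm1}$. We show that $\Phi$ is positive on the unstable manifolds of $\mu$, and deduce that it dominates every other fixed point.

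\subsection{A tree of arcs}
We make one construction for two choices of a set $\cZ\subset\cK$: either $\cZ=\{\sigma\in\cK:\Phi(\sigma)=0\}$ or $\cZ=\emptyset$. Let $d_\cZ(\sigma)$ be the uniform distance from $\sigma$ to $\cZ$, which is infinite in the second case. For a large constant $A$, put
\[
V(\sigma)=\min\{\ell(\sigma),\,A\,d_\cZ(\sigma)\}^\gamma\le1 .
\]
Then $\Phi(\sigma)\le\|\Phi\|V(\sigma)$. Call $\sigma$ \emph{large} if $V(\sigma)\ge\ell_0^\gamma$, and let $B=2e^{3\eps n}\ell_0^{-\gamma}$. Every $\sigma\in\cK$ has an $n$-tiling with
\begin{equation}\label{e.drift}
\sum_JW(J)V(\tau_J)\le
\begin{cases}
\frac B2V(\sigma)&\text{if $\sigma$ is large},\\[2pt]
\frac12V(\sigma)&\text{otherwise}.
\end{cases}
\end{equation}
Indeed, for large $\sigma$ use \eqref{e.T}. If $\sigma$ is not large and $\ell(\sigma)\le Ad_\cZ(\sigma)$, use \eqref{e.short}. If $d_\cZ(\sigma)=0$, then $\sigma\in\cZ$ by continuity of $\Phi$, and all $\tau_J$ lie in $\cZ$. If $0<Ad_\cZ(\sigma)<\ell(\sigma)$, apply Lemma~\ref{l.pair} to $\sigma$ and an arc $\tilde\sigma\in\cZ$ at distance less than $2d_\cZ(\sigma)$. The arcs $\tau_{\tilde J_i}$ lie in $\cZ$, so the sum is at most $(140e^{-2cn}+CA^{-\gamma})V(\sigma)\le V(\sigma)/2$.

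Fix such a tiling for each element of $\cK$. Starting from a root $\sigma\in\cK$, tile $\sigma$, then each $\tau_J$, and so on. Generation $q$ is a partition of $[0,1]$ into intervals $J$, with arcs $\tau_J=f^{qn}\sigma\pi_J\in\cK$. Here $\pi_J$ is a composition of $q$ maps with derivatives at most $1/2$. Hence
\begin{equation}\label{e.back}
\|(f^{-in}\tau_J)'\|_0\le2^{-i}\quad(0\le i\le q),\qquad|S_{qn}\phi\circ\sigma\circ\pi_J|_\alpha\le C,
\end{equation}
with $C$ independent of $q$ and $\sigma$. We define $W(J)$ and $\omega_J$ as before, with $qn$ in place of $n$.

Let $\cT$ be the set of uniform limits of large arcs $\tau_J$ whose generations tend to infinity, the roots being arbitrary. It is compact. Each $\tau\in\cT$ is a $C^1$ curve of constant speed at least $\ell_0$, with $d_\cZ(\tau)\ge\ell_0/A$, and its backward iterates shrink exponentially. By (P4), for $\mu$-almost every $x$, any $\tau\in\cT$ through $x$ is an arc of $W^u(x)$. Such a $\tau$ is $C^\infty$, and so it belongs to $\cK$.

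\begin{Lemma}\label{l.tree}
There is $\theta>0$ with the following property. Let $\Gamma\subset M$ be compact, with $\mu(\Gamma)>1-\theta$. Let $\cO$ be an open set of curves, for the uniform norm, that contains every $\tau\in\cT$ meeting $\Gamma$. Stop subdividing $J$ as soon as $\tau_J\in\cO$. Then, for every root, the sum $\Sigma_q$ of $W(J)V(\tau_J)$ over the unstopped intervals of generation $q$ tends to zero.
\end{Lemma}

\begin{proof}
Let $k(J)$ be the number of large proper ancestors of $J$. By \eqref{e.drift} and induction, the sum of $W(J)V(\tau_J)B^{-k(J)}$ over generation $q$ is at most $2^{-q}$. Define $\theta_1$ by $B^{\theta_1}=3/2$, and put $\theta=\theta_1/(3n)$. The intervals with $k(J)\le\theta_1q$ contribute at most $(3/4)^q$ to $\Sigma_q$.

Call the other unstopped intervals \emph{exceptional}. We claim that $\mu$ has a neighbourhood $U$ such that, for large $q$, we have $\mathbf e_{qn}(\sigma(t))\notin U$ on all exceptional intervals of generation $q$.

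If not, there are points $\sigma(t)$ in exceptional intervals, with $q\to\infty$, whose empirical measures converge to $\mu$. The large ancestors of generation at least $\theta_1q/2$ occupy a proportion at least $\theta_1/(2n)-o(1)>\theta$ of the $qn$ times. The proportion of times spent in any given neighbourhood of $\Gamma$ is eventually greater than $1-\theta$. So there are large arcs outside $\cO$ whose generations tend to infinity and whose distances to $\Gamma$ tend to zero. A limit of these arcs lies in $\cT\setminus\cO$ and meets $\Gamma$. This contradiction proves the claim.

For a large arc $\tau_J$, \eqref{e.back} gives $W(J)\le C\int_Je^{S_{qn}\phi\circ\sigma}|(f^{qn}\sigma)'|\,dt$. By the claim and Corollary~\ref{c.ld}, the contribution of the large exceptional intervals tends to zero. Thus the part $\Sigma_q'$ of $\Sigma_q$ that comes from large arcs tends to zero. By \eqref{e.drift}, $\Sigma_{q+1}\le\frac12\Sigma_q+\frac B2\Sigma'_q$, and the lemma follows.
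\end{proof}

\subsection{Positivity and domination}

\begin{Lemma}\label{l.pos}
For $\mu$-almost every $x$, every arc $\tau$ of $W^u(x)$ containing $x$ has $\Phi(\tau)>0$.
\end{Lemma}

\begin{proof}
The sets below are measurable, since $\Phi$ is continuous and local unstable manifolds vary continuously on Pesin sets.

Suppose that, for some $s>0$ and a set of points $x$ of positive measure, $\Phi$ vanishes on the $s$-neighbourhood of $x$ in $W^u(x)$. Almost every backward orbit visits this set infinitely often, and arcs of unstable manifolds shrink under $f^{-1}$. Hence $\Phi$ vanishes on all arcs of $W^u(x)$, for almost every $x$. Choose a compact set $\Gamma$ of such points, satisfying (P4), with $\mu(\Gamma)>1-\theta$. Take $\cZ=\{\Phi=0\}$. No $\tau\in\cT$ meets $\Gamma$, because it would belong to $\cZ$. So Lemma~\ref{l.tree} applies with $\cO=\emptyset$. For every $\sigma\in\cK$, summing over generation $q$,
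\[
\Phi(\sigma)\le\sum_JW(J)\Phi(\tau_J)\le\|\Phi\|\,\Sigma_q\longrightarrow0 .
\]
This contradicts $\Phi\ne0$.

Thus almost every $x$ lies in the support of $\Phi$ on the line $W^u(x)$. If $\Phi$ vanishes on an arc with endpoint $x$, then $x$ is isolated from one side in this support. Each line has only countably many such points, so they form a null set by (P4).
\end{proof}

\begin{Lemma}\label{l.dom}
If $\Psi\in\cB$ is real and $\cL\Psi\ge\Psi$, then $\Psi\le C\Phi$ for some $C>0$.
\end{Lemma}

\begin{proof}
Take $\cZ=\emptyset$, so that $V=\ell^\gamma$. Choose a compact set $\Gamma$ of points satisfying (P4) and Lemma~\ref{l.pos}, with $\mu(\Gamma)>1-\theta$. The curves of $\cT$ that meet $\Gamma$ form a compact subset of $\cK$ on which $\Phi>0$. So they have an open neighbourhood $\cO$ such that $\Phi\ge\kappa$ on $\cO\cap\cK$, for some $\kappa>0$.

Let $\sigma\in\cK$, and let $\omega>0$ satisfy $\|\omega\|_\alpha\le2\min\omega$. By \eqref{e.back}, $\|\omega_J\|_\alpha\le C\min\omega_J$ throughout the tree. Since $\cL^j\Psi\ge\Psi$ for all $j$,
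\[
\Psi(\sigma,\omega)\le\sum_J\Psi(\tau_J,\omega_J).
\]
The sum runs over the intervals stopped up to generation $q$ and the unstopped intervals of generation $q$. For a stopped interval,
\[
\Psi(\tau_J,\omega_J)\le C\|\Psi\|\min\omega_J\le C\kappa^{-1}\|\Psi\|\,\Phi(\tau_J,\omega_J),
\]
and the numbers $\Phi(\tau_J,\omega_J)$ add up to at most $\Phi(\sigma,\omega)$. The unstopped intervals contribute at most $C\|\Psi\|\|\omega\|_0\Sigma_q$, which tends to zero. So $\Psi(\sigma,\omega)\le C\Phi(\sigma,\omega)$, with $C$ independent of $\sigma$ and $\omega$.

Any strictly positive $\omega$ satisfies our condition after the arc is finely subdivided. Nonnegative $\omega$ are handled by adding a small constant.
\end{proof}

\begin{Prop}\label{p.simple}
The eigenvalue $1$ of $\cL_{f,\phi}$ is algebraically simple.
\end{Prop}

\begin{proof}
Let $\Phi$ be given by Proposition~\ref{p.radius}. It suffices to consider real functionals. If $\cL\Psi=\Psi$, let $s$ be the least real number with $\Psi\le s\Phi$. Then $\Phi'=s\Phi-\Psi$ is a nonnegative fixed point. If $\Phi'\ne0$, Lemma~\ref{l.dom} applied with $\Phi'$ in place of $\Phi$ gives $\Phi\le C\Phi'$, which contradicts the minimality of $s$. So $\Psi=s\Phi$.

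If there were a Jordan block, some $\Psi$ would satisfy $\cL\Psi=\Psi+\Phi$. Lemma~\ref{l.dom} would give $\Psi\le C\Phi$, and so $\Psi+j\Phi=\cL^j\Psi\le C\Phi$ for all $j$. This is impossible.
\end{proof}

\section{Regularity of thermodynamical quantities with respect to the map}\label{s.reg}

\subsection{Proofs of Theorems~\ref{t.holder} and~\ref{t.gap}}
Let $R_{g,\psi}(z)=(z-\cL_{g,\psi})^{-1}$. Proposition~\ref{p.LY} and Lemma~\ref{l.pert} are the hypotheses of the Keller--Liverani theorem \cite[Theorem 1 and Corollary 1]{KL}. With Proposition~\ref{p.simple}, it gives the following. For every small $\eta>0$, after shrinking $\cN$, the resolvents $R_{g,\psi}(z)$ exist and are uniformly bounded for
\begin{equation}\label{e.KL}
|z|\ge e^{-c/2},\qquad\operatorname{dist}(z,\operatorname{spec}\cL_{f,\phi})\ge\eta,
\end{equation}
and the projection $\Pi_{g,\psi}=\frac1{2\pi i}\oint_{|z-1|=\eta}R_{g,\psi}(z)\,dz$ has rank one. We take $1-\eta>e^{-\eps}$, and call $z(g,\psi)$ the eigenvalue inside the circle. It is holomorphic in $\psi$.

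Let $\psi$ be real. By Proposition~\ref{p.radius}, $P(g,\psi)\ge\log|z(g,\psi)|>-\eps$. For a large fixed $j$ and a small $\cN$, every $g$-invariant measure satisfies $\int\psi\,d\nu\le\frac1j\max S_j\psi<-\Delta/2$. Thus $\Delta(g,\psi)>0$, and $e^{P(g,\psi)}$ is both the spectral radius and an eigenvalue. The spectrum of $\cL_{f,\phi}$ lies in the closed unit disc, so by \eqref{e.KL} this eigenvalue is less than $1+\eta$. Hence
\[
z(g,\psi)=e^{P(g,\psi)},
\]
and Theorem~\ref{t.gap} is proved.

The function $\mathcal P(g,\psi)=\log z(g,\psi)$ extends the pressure holomorphically in $\psi$. Any equilibrium state $\mu$ of $(g,\psi)$ satisfies $P(g,\psi+sv)\ge P(g,\psi)+s\int v\,d\mu$ for real $s$ and $v$. Therefore
\begin{equation}\label{e.deriv}
\int v\,d\mu=\frac d{ds}\Big|_{s=0}\mathcal P(g,\psi+sv)\qquad(v\in C^\alpha(M)).
\end{equation}
So the equilibrium state is unique and analytic in $\psi$, and $\cH^\alpha$ is open.

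We turn to the dependence on $g$. Let $|z-1|=\eta$. The identity $R(z)=\sum_{i<j}z^{-i-1}\cL^i+z^{-j}R(z)\cL^j$ and \eqref{e.LY} give
\[
|R_{g,\psi}(z)\Psi|_{(0)}\le Ce^{5\eps j}|\Psi|_{(0)}+Ce^{(\eps-c)j}\|\Psi\|\qquad(j\ge0).
\]
Let $d=\|g-\tilde g\|_0$, and apply this to $\Psi=(\cL_{g,\psi}-\cL_{\tilde g,\psi})R_{\tilde g,\psi}(z)\len$. We have $\|\Psi\|\le C$, and $|\Psi|_{(0)}\le Cd^\gamma$ by \eqref{e.pert}. Choosing $j$ with $e^{(c+4\eps)j}$ comparable to $d^{-\gamma}$, we obtain
\[
|(R_{g,\psi}(z)-R_{\tilde g,\psi}(z))\len|_{(0)}\le Cd^{\gamma'},\qquad\gamma'=\gamma\,\frac{c-\eps}{c+4\eps}.
\]
By Proposition~\ref{p.radius}, there is $\sigma\in\cK$ with $\Pi_{f,\phi}\len(\sigma)\ne0$. After shrinking $\cN$, the denominator in
\[
z(g,\psi)=\frac{\oint z\,R_{g,\psi}(z)\len(\sigma)\,dz}{\oint R_{g,\psi}(z)\len(\sigma)\,dz}
\]
stays away from zero. Hence $|\mathcal P(g,\psi)-\mathcal P(\tilde g,\psi)|\le Cd^{\gamma'}$ for all $\psi$ in a complex ball about $\phi$. By \eqref{e.deriv} and Cauchy's estimate, the same bound holds for $\|\mu_{g,\psi}-\mu_{\tilde g,\psi}\|_\alpha^*$ on a smaller ball.

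Since $c$ does not depend on $\eps$, every exponent below $\min\{\alpha,\Delta/\lambda^+(f)\}$ is obtained. Finally, $g$ and $g^{-1}$ have the same pressure and the same equilibrium states, and $\|g^{-1}-\tilde g^{-1}\|_0\le Cd$ near $f$. Applying the result to $f^{-1}$ lets us replace $\lambda^+(f)$ by $\lambda(f)$. This proves Theorem~\ref{t.holder}. \qed

\subsection{Variation of lengths}
We need the general form of the reparametrization theorem of Yomdin and Gromov \cite{Yo1,Gr}; see also \cite{Bu}.

\smallskip
\noindent(YG) \emph{Let $F$ be a $C^\infty$ map of a closed manifold $Y$, let $\Theta:[0,1]^k\to Y$ be $C^\infty$, and let $\eps'>0$. There are $\rho,C>0$ such that each set $\Theta^{-1}(B_j(y,\rho))$ is covered by the images of at most $Ce^{\eps'j}$ maps $\chi:[0,1]^k\to[0,1]^k$ of class $C^1$ with $\|D(F^i\Theta\chi)\|_0\le1$ for $0\le i\le j$.}
\smallskip

Let $(f_t)$ and $\phi$ be as in Theorem~\ref{t.var}, fix an arc $\sigma$, and put
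\[
Z_j(t,\psi)=\cL_{f_t,\psi}^j\len(\sigma)=\int_0^1e^{S_j\psi(\sigma(u))}|(f_t^j\sigma)'(u)|\,du .
\]

\begin{Lemma}\label{l.var}
Let $\eta>0$, and let $I$ be a compact interval on which $P(f_t,\phi)<\eta$. There are absolutely continuous measures $\nu_j$ on $I$, with $\nu_j(I)\le Ce^{3\eta j}$, such that
\[
|Z_j(t,\psi)-Z_j(t',\psi)|\le\nu_j([t,t'])
\]
for all $t<t'$ in $I$ and all complex $\psi$ with $\|\psi-\phi\|_1<\eta$.
\end{Lemma}

\begin{proof}
Extend the family from $I$ to a circle of parameters, keeping $P(f_t,\phi)<\eta$. Let $F(\xi,t)=(\hat f_t\xi,t)$ on $Y=X\times S^1$. An ergodic measure of $F$ lives over one parameter. It has the same entropy as its projection to $M$, because $\hat f_t$ acts by homeomorphisms between the circle fibres of $X$ \cite{LW}. Hence the pressure of $\phi$ for $F$ is at most $\eta$.

Let $\vartheta$ be the Liouville form on $X$, so that $\hat\tau^*\vartheta=|\tau'|\,du$ for every arc $\tau$. Define $G_i:[0,1]\times I\to X$ by $G_i(u,t)=\hat f_t^i(\hat\sigma(u))$, and let $S=\sum_{i<j}\psi\circ G_i$. Then $Z_j(t,\psi)$ is the integral of the $1$-form $e^SG_j^*\vartheta$ over $[0,1]\times\{t\}$. By approximation we may suppose that $\psi$ is smooth, with $\|\psi-\phi\|_0<\eta$ and with gradient bounded by a fixed constant. We have
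\[
d(e^SG_j^*\vartheta)=e^S\Big(G_j^*d\vartheta+\sum_{i<j}G_i^*d\psi\wedge G_j^*\vartheta\Big).
\]
Let $x_k$ be the Euclidean coordinates, so that $d\psi$ is a combination of the $dx_k$ with bounded coefficients. Put $w=\exp(\eta j+\sum_{i<j}\phi\circ G_i)$, so that $|e^S|\le w$. Consider the measure
\[
Cw\Big(|G_j^*d\vartheta|+\sum_{i<j}\sum_k|G_i^*dx_k\wedge G_j^*\vartheta|\Big)\quad\text{on }[0,1]\times I,
\]
and the measure $w\,|G_j^*\vartheta|$ on $\{0,1\}\times I$. Let $\nu_j$ be the projection of their sum to $I$. It does not depend on $\psi$. Stokes' theorem on $[0,1]\times[t,t']$ gives the required inequality.

To bound the total mass, apply (YG) with $\eps'=\eta/4$ to $\Theta(u,t)=(\hat\sigma(u),t)$ and to its restrictions to the two sides. Decrease $\rho$ so that $\phi$ varies by at most $\eta/4$ on $\rho$-balls. The pull-back by $\chi$ of each of the forms above is bounded by a constant. By the area formula, the set $\Theta^{-1}(B_j(y,\rho))$ therefore has mass at most $C(j+1)e^{3\eta j/2}e^{S_j\phi(y)}$. Summing over a maximal separated set, (P1) gives $\nu_j(I)\le C(j+1)e^{11\eta j/4}\le Ce^{3\eta j}$.
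\end{proof}

\subsection{Proof of Theorem~\ref{t.var}}
Fix $p>1$. By compactness, it suffices to show that each parameter $t_*$ has a neighbourhood on which the $p$-variation is finite. Let $f=f_{t_*}$, and normalize $P(f,\phi)=0$. Fix the space $\cB$, with $\alpha=1$, and an arc $\sigma$ with $\Pi_{f,\phi}\len(\sigma)\ne0$.

To remove the other eigenvalues of modulus one, we use $T=(\mathrm{Id}+\cL_{f_t,\psi})/2$. For small $c_1>0$, the circle $|1+z|=2e^{-2c_1}$ lies in $|z|\ge e^{-c/2}$ and encloses all the spectrum of $\cL_{f,\phi}$ except $1$. By the uniform resolvent bound on this circle,
\[
Y_j(t,\psi):=T^j\len(\sigma)=\zeta^j\,\Pi_{f_t,\psi}\len(\sigma)+O(e^{-2c_1j}),\qquad\zeta=\zeta(t,\psi)=\frac{1+z(f_t,\psi)}2,
\]
uniformly for $(t,\psi)$ near $(t_*,\phi)$. The coefficient of $\zeta^j$ stays away from zero. Note that $Y_j=2^{-j}\sum_i\binom jiZ_i$ is an average of $Z_0,\dots,Z_j$.

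Now choose $0<\eta<c_1$ with $4\eta<(p-1)c_1$. Take a compact interval $I$ that is a neighbourhood of $t_*$ in $[0,1]$, and a complex ball about $\phi$ of radius less than $\eta$. We take them so small that $P(f_t,\phi)<\eta$ and $|\zeta|\ge e^{-\eta}$ there. For all large $j$,
\[
|Y_j|\ge e^{-\eta j}/C,\qquad|Y_{j+1}/Y_j-\zeta|\le Ce^{-c_1j}.
\]
The ratios $Y_{j+1}/Y_j$ are bounded, so Lemma~\ref{l.var} gives
\[
|\zeta(t,\psi)-\zeta(t',\psi)|\le Ce^{-c_1j}+Ce^{\eta j}\sum_{i\le j+1}\nu_i([t,t']).
\]
The same bound holds for $\mathcal P=\log(2\zeta-1)$, and it is uniform in $\psi$. By \eqref{e.deriv} and Cauchy's estimate, there are a constant $C_2$ and absolutely continuous measures $m_j$ such that
\begin{equation}\label{e.D}
D(t,t')\le C_2e^{-c_1j}+m_j([t,t']),\qquad m_j(I)\le Ce^{4\eta j}.
\end{equation}
After increasing $C_2$, this holds for all $j\ge0$, and also $D\le C_2$ on $I$.

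Consider any $t_0<\dots<t_m$ in $I$. By \eqref{e.D}, at most $Ce^{(c_1+4\eta)j}$ of the increments $D(t_{i-1},t_i)$ exceed $2C_2e^{-c_1j}$. Therefore
\[
\sum_iD(t_{i-1},t_i)^p\le C\sum_{j\ge0}e^{(c_1+4\eta)j}e^{-pc_1j}<\infty,
\]
and the bound does not depend on the partition.

Finally, let $E$ be the set of parameters at which $D(t,t+s)=O(|s|^\kappa)$ fails. Each $t\in E$ admits arbitrarily small $s$ with $D(t,t+s)>|s|^\kappa$. By Vitali's covering lemma, there are disjoint intervals $[t_i-|s_i|,t_i+|s_i|]$ of this kind, as short as we wish, whose fivefold enlargements cover $E$. The sum $\sum_i|s_i|^{\kappa p}$ is at most the supremum in the theorem. So $E$ has Hausdorff dimension at most $\kappa p$, for every $p>1$. \qed

\section{Applications: non-uniformly expanding maps}\label{s.appl}

We return to the setting of \cite{ARS}. Let $M$ be a closed connected manifold of any dimension. A local diffeomorphism $f$ is \emph{strongly topologically mixing} if every nonempty open set has an iterate equal to $M$. Given $\varsigma\in(0,1)$, let $\Sigma_\varsigma(f)$ be the set of points where the Birkhoff averages of $\log\|Df^{-1}\|$ have upper limit at most $\log\varsigma$. A potential is \emph{$\varsigma$-hyperbolic} if its relative pressure \cite{Pe} on the complement of $\Sigma_\varsigma(f)$ is smaller than $P(f,\phi)$. For fixed $f$, this condition is open in the supremum norm.

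Here the transfer operator is the usual one,
\[
\cL_{f,\phi}u(x)=\sum_{f(y)=x}e^{\phi(y)}u(y).
\]
For such a map and a H\"older $\varsigma$-hyperbolic potential, Ramos and Viana \cite{RV} proved that the equilibrium state is unique. They also proved that $e^{P(f,\phi)}$ is the spectral radius of $\cL_{f,\phi}$ on $C^0(M)$, and that the dual operator has an eigenmeasure with this eigenvalue.

\begin{maintheorem}\label{t.nue}
Let $(f_t)$ be a smooth family of strongly topologically mixing local diffeomorphisms. Let $\phi$ be Lipschitz and $\varsigma$-hyperbolic for every $f_t$. Then the pressure and the equilibrium state are H\"older continuous in $t$, and all conclusions of Theorem~\ref{t.var} hold.
\end{maintheorem}

\begin{proof}
We check the properties used in Section~\ref{s.reg}. The space is $\cB=C^\gamma(M)$ and the weak norm is $\|\cdot\|_0$. The function $1$ replaces $\len$, and integration against volume replaces evaluation on $\sigma$. Fix $f=f_{t_*}$ and normalize $P(f,\phi)=0$.

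\emph{The inequalities \eqref{e.LY} and \eqref{e.pert}.} An ergodic measure carried by the complement of $\Sigma_\varsigma(f)$ has free energy at most the relative pressure of that set \cite{Pe}. So $\int\log\|Df^{-1}\|\,d\mu_{f,\phi}<0$. Since the entropy is upper semicontinuous and the equilibrium state is unique, this integral is the derivative at $\gamma=0$ of $P(f,\phi+\gamma\log\|Df^{-1}\|)$. Fix $\gamma\in(0,1)$ and $c>0$ such that this pressure is less than $-2c$.

The sets $f^{-n}(x)$ are $(n,\rho)$-separated for a fixed $\rho$. So (P1) gives, for any $\eps>0$ and all large $n$,
\[
\sum_{f^n(y)=x}e^{S_n\phi(y)}\le e^{\eps n},\qquad\sum_{f^n(y)=x}e^{S_n\phi(y)}\|Df^n(y)^{-1}\|^\gamma\le e^{-2cn}.
\]
For fixed $n$, these bounds persist up to a factor $2$ for $(g,\psi)$ near $(f,\phi)$. If $x$ and $x'$ are close enough, their preimages under $g^n$ pair off with $|y-y'|\le2\|Dg^n(y)^{-1}\||x-x'|$. Hence
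\[
|\cL_{g,\psi}^nu|_\gamma\le4e^{-2cn}|u|_\gamma+C\|u\|_0,
\]
as for expanding maps \cite{GuL}, and \eqref{e.LY} follows. The preimages under $g$ and $\tilde g$ pair off at distance at most $C\|g-\tilde g\|_0$, which gives \eqref{e.pert}. Holomorphy in $\psi$ is clear.

\emph{The leading eigenvalue.} Integrating against the eigenmeasure shows that $(z-\cL_{f,\phi})^{-1}1$ has a pole at $1$. Its leading coefficient is a fixed function $h\ge0$. A nonnegative fixed function with a zero vanishes on a dense backward orbit, hence identically. So $h>0$, and every real fixed function $u$ equals $\max(u/h)\,h$. The powers of $\cL_{f,\phi}$ are bounded on $C^0(M)$, so there is no Jordan block. The pole argument also applies to $f_t$, for $t$ near $t_*$, and to real $\psi$ close enough to $\phi$. Thus $z(f_t,\psi)=e^{P(f_t,\psi)}$ for these $\psi$, and \eqref{e.deriv} holds at $(f_t,\phi)$.

\emph{Lemma~\ref{l.var}.} Let $Z_j(t,\psi)=\int\cL_{f_t,\psi}^j1\,d\mathrm{vol}$, $G_i(y,t)=f_t^i(y)$ and $S=\sum_{i<j}\psi\circ G_i$. The map $(y,t)\mapsto(G_j(y,t),t)$ is a covering. Differentiating in $t$ along its inverse branches and changing variables, we get
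\[
|Z_j(t,\psi)-Z_j(t',\psi)|\le\int_{M\times[t,t']}|d(e^S)\wedge G_j^*\mathrm{vol}| .
\]
Cover $M\times I$ by finitely many smooth cubes, and apply (YG) to $F(y,t)=(f_ty,t)$. The rest of the proof of Lemma~\ref{l.var} is unchanged.
\end{proof}

\section{Examples}\label{s.ex}

\begin{Ex}
Consider the standard family $f_k(x,y)=(2x-y+k\sin2\pi x,\ x)$ on the torus. Obata \cite{Ob} proved that, for all large $k$, it has a unique measure of maximal entropy, and the entropy is positive. So Theorem~\ref{t.var} applies on every compact interval of large parameters, with no parameter excluded. The entropy and the measure of maximal entropy have finite $p$-variation there for all $p>1$. At almost every such $k$ they are H\"older with every exponent less than one.
\end{Ex}

The next example is a homoclinic bifurcation of the kind studied by Palis and Takens \cite{PT}.

\begin{Ex}[Proof of Theorem~\ref{t.sharp}]
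Let $u=2^{-1/\kappa}<1/2$, and let $0<s<u$ be small. Put $Q=[0,1]^2$, $Q_0=[0,u]\times[0,1]$ and $Q_1=[1-u,1]\times[0,1]$. Let $f$ be Smale's horseshoe map of the sphere, with
\[
f(x,y)=(x/u,\ sy)\ \text{ near }Q_0,\qquad f(x,y)=((1-x)/u,\ 1-sy)\ \text{ near }Q_1 .
\]
As usual, the gap between $Q_0$ and $Q_1$ is mapped into a cap on the right of $Q$, and this cap is mapped into a forward invariant cap on the left of $Q$. The nonwandering set consists of the horseshoe, a sink and a source. We take the eigenvalues at the source to have modulus less than $1/u$.

Take a small quarter circle centred at $(u,0)$ in the quadrant $\{x\ge u,\ y\le0\}$, and let $\Omega$ be a thin closed disc containing it in its interior. Then $\Omega^+=\Omega\cap\{y\ge0\}$ lies in the gap, and $\Omega$ misses $Q_0\cup Q_1$. By pushing a finger along the quarter circle, we obtain a smooth family of diffeomorphisms $\chi_t$, supported in the interior of $\Omega$, with two properties. First, $\chi_0(\Omega^+)\subset\{x\ge u\}$. Second, for small $t>0$, the curve $\chi_t(\Omega\cap\{y=0\})$ reaches the line $x=u-t$. Put $f_t=f\circ\chi_t$. On $\Omega$ we have
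\begin{equation}\label{e.three}
f^3(x,y)=\big((u-x)/u^3,\ s-s^3y\big).
\end{equation}

\emph{The map $f_0$.} By \eqref{e.three}, three steps after a visit to $\Omega$ an orbit lies in $Q$ or in the left cap. So a second visit must occur in $Q$, hence in $\Omega^+$. The map $\chi_0$ then sends the point into $\{x\ge u\}$. By \eqref{e.three}, its orbit goes to the left side of $Q$ or to the left cap, and never returns. Thus no orbit visits $\Omega$ more than twice.

It follows that $f_0$ and $f$ have the same invariant measures, with the same entropies and exponents. So $\htop(f_0)=\log2$ and the measure of maximal entropy is unique. Also $\lambda^+(f_0)=\log(1/u)$ and $\lambda^+(f_0^{-1})\ge\log(1/s)$. Hence $\htop(f_0)/\lambda(f_0)=\kappa$.

\emph{The maps $f_t$.} Call \emph{crossing} an arc in $Q$ that joins its two vertical sides. A crossing contains a subarc in $Q_0$ and a subarc in $Q_1$ whose images are crossings. We call these the moves $0$ and $1$.

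Let $L$ be a Lipschitz constant for all $\chi_t$. Let $m_s$ and $m_u$ be the least integers with $Ls^{m_s}\le t/2$ and $u^{m_u}\le t/2$. After $m_s$ consecutive moves $0$, a crossing lies in $\{0\le y\le s^{m_s}\}$. It then contains a subarc in $\Omega^+$ whose image under $\chi_t$ runs across the strip $u-t/2\le x\le u$. By \eqref{e.three}, part of this subarc becomes a crossing after $m_u+3$ iterates. We call this the move $*$.

Consider the words made of the blocks $0$, $1$ and $0^{m_s}*$. These blocks have durations $1$, $1$ and $m=m_s+m_u+3$. Distinct words of total duration $j$ determine subarcs of a fixed crossing with disjoint interiors, and $f_t^j$ maps each of them onto a crossing. Their number satisfies $N_j=2N_{j-1}+N_{j-m}$. So it grows at the rate of the root $z>2$ of $z=2+z^{1-m}$, which satisfies $z\ge2+2^{-m}$. For a $C^\infty$ map, the growth rate of lengths is at most the entropy \cite{Yo1}. Therefore
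\[
\htop(f_t)-\log2\ \ge\ C^{-1}2^{-m}\ \ge\ C^{-2}\,t^{\,\kappa+\log2/\log(1/s)} .
\]
It remains to choose $s$ so small that the exponent is less than $\kappa'$. \qed
\end{Ex}

\end{document}
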